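\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rmk}{Remark}
\newenvironment{remark}{\begin{rmk}\rm}{\end{rmk}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fI}{\mathfrak i}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fz}{\mathfrak z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
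\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}
\title{Reduction of Line Foliations to Multiplicity One in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}
We show that a one dimensional foliation, in an ambient space of any dimension, has a non-singular birational model on which every singular point has a non-zero linear part. We first make the singularities non-nilpotent on an orbifold, by local uniformization and patching. We then remove the stabilizers, keeping control of the linear part.

Fix an algebraically closed field $k$ of characteristic zero and a projective variety $M_0$ over $k$, with dimension $n$ and function field $K$. Our result is the following.

\begin{theorem}[Reduction to multiplicity one]\label{main}
Let $\cL\subset\Der_kK$ be a foliation by lines, with $n$ arbitrary. There is a birational morphism $\pi:M\to M_0$, with $M$ non-singular and projective, such that $\cL$ has multiplicity at most one at every point of $M$. In particular, $\cL$ is log-elementary everywhere on $M$.

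If $M_0$ is non-singular, we can take $\pi$ to be an isomorphism over the non-singular points of $\cL$, with $\cL$ elementary over the elementary points.
\end{theorem}

Here $\cL$ is a one dimensional $K$-subspace. At a non-singular closed point $p$ of a model, the module $\cL\cap\Der_k\cO_p$ has a generator $\xi=\sum a_i\partial/\partial z_i$. The \emph{multiplicity} is the least order of the $a_i$ at $p$. The point is \emph{elementary} if $\xi$ is non-singular or has non-nilpotent linear part. It is \emph{log-elementary} if the coefficients have least order at most one in some frame where some of the $\partial/\partial z_i$ are replaced by $z_i\partial/\partial z_i$. Multiplicity at most one is the case where none is replaced, so it is the stronger condition.

For $n=2$ the theorem is due to Seidenberg \cite{Sei}. For $n=3$, Cano, Roche and Spivakovsky \cite{CRS} constructed a log-elementary model, following the local results of \cite{Can}. Still for $n=3$, Panazzolo \cite{Pan} and McQuillan and Panazzolo \cite{MP} reach elementary points by weighted blow-ups. Rebelo and Reis \cite{RR} reduce germs to elementary and persistent nilpotent points by ordinary blow-ups. The examples of Sanz and Sancho show that nilpotent points cannot be avoided on non-singular models (see \cite{CRS,Pan,MP}), so ``multiplicity at most one'' cannot be replaced by ``elementary'' in Theorem \ref{main}. For $n\geq4$, absolutely isolated singularities are treated in \cite{CCS}. We know of no earlier general result on non-singular varieties in these dimensions, even for log-elementary points; see the survey \cite{CS}.

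As in the global theorem of \cite{CRS}, the morphism $\pi$ is not constructed as a composition of blow-ups with non-singular centers. We do not know whether this can be required.

The proof is organized as follows. In Part 1 we obtain

\begin{theorem}\label{orb}
Assume that $M_0$ is non-singular. There is an orbifold $\cX\to M_0$ with projective coarse space, isomorphic to $M_0$ over the elementary points, on which $\cL$ is spanned by a nowhere nilpotent section $\xi$ of $T\otimes L$. Here $L$ is a line bundle on which the stabilizers act faithfully.
\end{theorem}

This is a statement of the type proved for $n=3$ in \cite{MP}. A reduction to non-nilpotent points on quotient charts also appears in the recent preprint \cite[Theorem C.1]{Ent}. We claim no priority for Theorem \ref{orb}. We prove it in full because we also need it for formal center manifolds, in the form of Proposition \ref{patch}.

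Part 2 deduces Theorem \ref{main}. At a singular point with stabilizer $\mu_m$, the non-zero eigenvalues come in cycles of length $m$. Two cycles are enough to keep a non-zero linear part while the stabilizer is removed. When there is only one cycle, we apply Part 1 to the center manifold. This either provides a substitute for the second cycle or makes the slow dynamics harmless. Explicit weighted blow-ups and one last invariant blow-up then finish the proof.

\section{Vector fields on orbifolds}
\subsection{Conventions}
Schemes are of finite type over a ring $B$. This ring is $k$, except for center manifolds, where it is a quotient of an adic completion of a finitely generated $k$-algebra. All these schemes are excellent. We write $\Omega$ for the finite module of differentials (continuous on $B$) and $T$ for its dual. On a regular scheme $\Omega$ is locally free, and regular parameters have independent differentials.

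An \emph{orbifold} is an integral separated Deligne--Mumford stack $[P/\mathbb T]$ with trivial generic stabilizer, where $P$ is regular, $\mathbb T$ is a torus and the coarse space is a scheme. It is covered by open charts $[\Spec A/G]$ with $G$ finite diagonalizable. All our modifications are projective on coarse spaces.

A \emph{field} is a non-zero section $\xi$ of $T\otimes L$, with $L$ a line bundle. On a chart it is a semi-invariant derivation. Let $\fn(\xi)$ be the ideal generated by $\xi\cO$ and by the non-leading coefficients of the characteristic polynomial of the Jacobian matrix of $\xi$. It does not depend on the coordinates and it is invariant by $\xi$. Its zeros are the \emph{nilpotent} points. The \emph{rank} of a singular point is the number of non-zero eigenvalues.

For a real valuation $\omega$ we put
$$\deg_\omega\xi=\inf_{f\neq0}\big(\omega(\xi f)-\omega(f)\big).$$
Divisorial valuations are taken with any positive normalization. For them the degree does not change in finite extensions, which are tame. Thus it can be computed on any chart. The following criterion is essentially \cite[I.ii.4]{MP}.

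\begin{lemma}\label{nil}
If $\xi$ is nilpotent at $p$, there is a monomial divisorial valuation $\omega$ centered at $p$ with $\deg_\omega\xi\geq1$. Conversely, if $\omega$ is divisorial and $\deg_\omega\xi>0$, then $\xi$ is nilpotent at the center of $\omega$.
\end{lemma}
\begin{proof}
Take parameters $x_1,\dots,x_d$ in which the linear part sends $x_j$ into the span of the later ones, and give $x_j$ the weight $d+j-1$. For the converse, $\omega(\xi^lf)$ tends to infinity with $l$, for every $f$. By Izumi's inequality $\omega\leq C\operatorname{ord}$ (see \cite{Ree}), so does the order of $\xi^lf$.
\end{proof}

\subsection{Lifting derivations}
A derivation lifts to the blow-up of an invariant ideal. It also lifts to the normalization, and it preserves the associated primes of an invariant ideal \cite{Sei2}.

``Resolution'' always refers to the following theorem of Temkin \cite[\S1.1]{Tem}. Let $X$ be a reduced noetherian quasi-excellent $\QQ$-scheme and $Z$ a nowhere dense closed subscheme, possibly empty. There is a sequence of blow-ups, supported over $Z\cup X_{\rm sing}$, that makes $X$ regular and the inverse image of $Z$ a divisor with simple normal crossings support. This sequence commutes with regular morphisms.

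A derivation $\partial$ of $A$ that preserves the ideal of $Z$ preserves all the centers, hence lifts to the resolution. To see this, apply functoriality to $A\to A[[\epsilon]]$ and to the automorphism $\exp(\epsilon\partial)$.

\subsection{Cyclic models}
We call $L$ \emph{faithful} if all the stabilizers act faithfully on it. They are then cyclic.

Let $L$ be a line bundle on a normal stack with coarse space $q:\cX\to X$. Resolve the cone $\Spec_X\bigoplus_{j\in\mathbb Z}q_*L^j$ and divide by $\Gm$. We call the result the \emph{cyclic model} of $(\cX,L)$; compare with relative destackification \cite{BR}. It is an orbifold on which $L$ is faithful. It depends only on $X$ and on the $\QQ$-divisor $L$, and it equals $\cX$ wherever $\cX$ is regular and $L$ is faithful. On a chart the cone is $\Spec A[t^{\pm1}]^G$. Therefore \emph{local sections of $L^j$ and of $T\otimes L^j$ lift to the cyclic model.}

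\part{Reduction on orbifolds}
\section{Marked systems}\label{systems}
In this section $(R,\fm,\kappa)$ is the local ring of $P$ at a $\mathbb T$-invariant point, so that $\dim R$ is bounded by the dimension of the orbifold. Let $\cD$ be its module of derivations. All the given functions and derivations are homogeneous. The submodules constructed from them are generated by homogeneous elements, and we always choose such elements.

\subsection{Frames and thresholds}
A \emph{system} $\Sigma$ is a finite list of marked functions $(f,a)$ and marked derivations $(\zeta,a)$, with $a\in\QQ$. The derivations are called \emph{letters}. Words and Lie monomials in the letters are marked by the sum of the marks.

Let $\cA^a$ be the ideal generated by the products $\prod Q_if_i$ of total mark at least $a$. Here $Q_i$ is a word, and $f_i$ is a marked function or any element of $R$ with mark $0$. Let $\cG^a$ be the sum of the $\cA^b\lambda$, where $\lambda$ is a Lie monomial of mark at least $a-b$. Marks add under products, under brackets and under the action of $\cG$ on $\cA$. The elements of $\cA^a$ and $\cG^a$, with mark $a$, are said to be \emph{derived} from $\Sigma$.

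A \emph{monomial valuation} of $\hat R=\kappa[[x_1,\dots,x_d]]$ is given by a coefficient field, parameters and weights $w_j\geq0$. It \emph{satisfies} $\Sigma$ if $v(f)\geq a$ and $\deg_v\zeta\geq a$ for all the members of $\Sigma$. It then satisfies the derived elements too. We call $\Sigma$ \emph{active} if some monomial valuation satisfies it.

A \emph{frame} of length $r$ in $\Sigma$ consists of members $(y_i,w_i)$ and $(\partial_i,-w_i)$, $1\leq i\leq r$, with $w_i>0$ and $\partial_iy_j=\delta_{ij}$. Let $\cD_y$ be the module of derivations that kill all the $y_i$. For $c\geq0$, let $\Sigma_c$ be $\Sigma$ together with a basis of $\cD_y$ marked $-c$. We call these new members the \emph{$c$-letters}.

The next lemma is a version of the privileged coordinates of sub-Riemannian geometry \cite{Bel,LM}.

\begin{lemma}\label{mon}
Assume that $\cA^a\subset\fm$ for all $a>0$, for the system $\Sigma_c$. Then
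\begin{equation}\label{word}
v(f)=\min\{a;\ Qf\text{ is a unit for some word $Q$ of mark }-a\}
\end{equation}
is a monomial valuation satisfying $\Sigma_c$. Its parameters can be chosen with $x_i=y_i$, of weight $w_i$, for $i\leq r$, and with $w_j\leq c$ for $j>r$. Moreover, there are $X_j\in\cG^{-w_j}$ normalizing $\cD_y$ such that
\begin{equation}\label{pbw}
v(f)=\min\{w(\alpha);\ X^\alpha f\text{ is a unit}\},
\end{equation}
where $X^\alpha=X_1^{\alpha_1}\cdots X_d^{\alpha_d}$ and $w(\alpha)=\sum\alpha_jw_j$.
\end{lemma}
\begin{proof}
Put $X_i=\partial_i$ for $i\leq r$. For $a\geq0$, let $V_a$ be the image of $\cG^{-a}\cap\cD_y$ in the dual of $\fm/(\fm^2+(y))$. This filtration is exhaustive at $a=c$. Choose $X_j\in\cG^{-w_j}\cap\cD_y$, $j>r$, giving an adapted basis. For $\zeta\in\cG^{-a}$ we have $\zeta-\sum\zeta(y_i)\partial_i\in\cG^{-a}\cap\cD_y$. Hence $\zeta$ is a combination of the $X_j$ with $w_j\leq a$, plus an element of $\cG^{-a}$ that preserves $\fm$.

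The map $f\mapsto\sum(X^\alpha f\bmod\fm)\,x^\alpha/\alpha!$ is a ring isomorphism $\hat R\to\kappa[[x]]$ sending $y_i$ to $x_i$. Thus (\ref{pbw}) defines a monomial valuation $v$. We claim that if $\zeta_j\in\cG^{a_j}$ and $v(f)>-\sum a_j$, then $\zeta_1\cdots\zeta_lf$ is not a unit.

We argue by induction on $l$, the case $l=0$ being clear. Commutators give shorter words, so the residue class of $\zeta_1\cdots\zeta_lf$ is symmetric in the $\zeta_j$, and therefore $R$-multilinear. Moving one factor to the left, we see that the class vanishes if some $a_j>0$. If all $a_j\leq0$, it vanishes when some $\zeta_j$ preserves $\fm$. So we are reduced to the $X^\alpha$ with $w(\alpha)<v(f)$, and the claim follows.

The claim shows that $v$ satisfies the letters. It satisfies the marked functions because $X^\alpha\cA^a\subset\cA^{a-w(\alpha)}$. Expanding the $X_j$ in terms of letters gives (\ref{word}).
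\end{proof}

\begin{remark}\label{marks}
The proof works for marks in any ordered $\QQ$-vector space, provided that the jumps of $V_a$ are attained. For real marks, replace $\cG^a$ by $\bigcap_{b<a}\cG^b\hat R$. The jumps are then attained, by Chevalley's lemma. So the hypothesis of Lemma \ref{mon} implies that $\Sigma_c$ is active for real $c$ as well.
\end{remark}

\begin{lemma}\label{acc}
If $\Sigma$ is active, there is a least $c\geq0$ such that $\Sigma_c$ is active. This number, the \emph{threshold}, is rational. For systems with given marks and frame length, in bounded dimension, there is no infinite strictly increasing sequence of thresholds.
\end{lemma}
\begin{proof}
The system $\Sigma_c$ is active for large $c$, and the hypothesis of Lemma \ref{mon} is a closed condition on $c$. So the minimum exists.

Take the parameters given by Lemma \ref{mon} at the minimum. The weights that satisfy $\Sigma$ in these parameters form a rational polyhedron. It is determined by the monomial ideals generated by the supports of the $f$, the $\zeta x_j$ and the $\zeta(\kappa)$, and it grows when these ideals shrink. Each of its points satisfies $\Sigma_{c'}$ with $c'=\max_{j>r}w_j$, the empty maximum being $0$. So the threshold is the minimum of $c'$ on the polyhedron, and it is rational.

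Antichains of monomial ideals are finite \cite{Mac}, and ascending chains are stationary. Hence any infinite sequence of systems has two terms such that all the ideals of the later one lie in those of the earlier one. The later threshold is then not larger.
\end{proof}

\subsection{Prolongation of frames}
Assume that $c>0$ is rational and that $\Sigma_c$ is active, with valuation $v$ given by (\ref{word}). We say that the frame \emph{can be prolonged} if $\zeta f$ is a unit for some $b>0$, $f\in\cA^b$ and $\zeta\in\cG^{-b}\cap\cD_y$. In that case
$$y_{r+1}=f,\qquad \partial_{r+1}=\zeta/\zeta(f),\qquad \partial_i-\partial_i(f)\partial_{r+1}\quad(i\leq r)$$
give a derived frame of length $r+1$. This plays the role of maximal contact. It may fail at the threshold, as for the letter $(yz\,\partial/\partial z,1)$.

Let $\cI^a\subset\cG^a$ be the smallest filtration by submodules that contains the $c$-letters and is stable, with addition of marks, under multiplication by $\cA$ and brackets with $\cG$.

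\begin{lemma}\label{slack}
If the frame cannot be prolonged, then $v(\zeta f)>a+b$ for all $\zeta\in\cI^a$ and $f\in\cA^b$.
\end{lemma}
\begin{proof}
The property is stable under the operations defining $\cI$, so we may take a $c$-letter $\zeta$. If $v(\zeta f)=b-c$, then $X^\alpha\zeta f$ is a unit for some $\alpha$ with $w(\alpha)=b-c$. This is a sum of terms $\zeta'X^\beta f$, where $\zeta'\in\cD_y$ is an iterated bracket of $\zeta$ with some of the $X_j$. The marks of $\zeta'$ and $X^\beta f$ are opposite, and the first is at most $-c$. One term is a unit, so the frame can be prolonged.
\end{proof}

Put $u=\max w_j$ and $H^N=\{f\in R;\ v(f)\geq N\}$. The following lemma replaces maximal contact when the latter fails.

\begin{lemma}\label{loop}
Assume that $c>0$ is the threshold and that the frame cannot be prolonged. For every $N$ there is an ideal $\fz\supset H^N$ with
$$v(\fz)\leq u,\qquad \fz\subset\cI^0(\fz)+H^N.$$
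\end{lemma}
\begin{proof}
Put $\fw_0=R$ and $\fw_{l+1}=\cI^0(\fw_l)$. These ideals decrease and are stable under $\cG^0$. By (\ref{pbw}), the prime $\mathfrak q=\{v>0\}$ is the largest proper ideal stable under $\cG^0$. Hence each $\fw_l+H^N$ is $\mathfrak q$-primary or trivial. As $H^N$ contains a power of $\mathfrak q$, this sequence is stationary. We take its stable value for $\fz$. It remains to prove that $v(\fw_l)\leq u$ for all $l$. Suppose the contrary.

\emph{First step: a chain of modules.} Let $S=\operatorname{gr}_v\hat R$, a polynomial ring over $S_0$ with variables of degree at most $u$. Let $\fg$ be the graded Lie algebra generated by the initial forms of the letters, taken in the degree given by their marks. Let $\fI$ be its ideal generated by the $c$-letters. By Lemma \ref{slack} and continuity, $\fI$ kills $S_0$. By our supposition, $\fI_0$ acts nilpotently on $S_{\leq u}$, hence on each graded piece of $\Der_{S_0}S$.

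Let $F$ be the ring of elements of $S\otimes\operatorname{Frac}S_0$ killed by $\fI$. Then $M=F\fI$ is a graded module over the Lie algebra $\tilde\fg=\fg\ltimes F$, in which $\fI$ is an ideal. Its degrees are discrete and bounded below, and its pieces have finite dimension over $\operatorname{Frac}S_0$. Fix an upper bound $D\geq0$ for the marks of the letters. We claim that there are submodules $0=M^0\subset\dots\subset M^\ell$ with
$$M^\ell_{\leq D}=M_{\leq D},\qquad (\fI M^j)_{\leq D}\subset M^{j-1}.$$
Indeed, let $V\neq0$ be the space of elements of lowest degree killed by $\fI_0$. The submodule it generates is $M'=U(\tilde\fg_{>0})V$. The submodule $\fI M'=U(\tilde\fg_{>0})\fI_{>0}V$ has no part in that lowest degree. The claim follows by induction on $\dim M_{\leq D}$, applied to the subquotients $\fI M'$ and $M/M'$.

\emph{Second step: long brackets vanish.} Call a Lie monomial \emph{low} if it and all its sub-brackets have mark at most $D$. In the free Lie algebra on the letters, let $\Lambda$ be the span of the low monomials. Let $\mathfrak p$ be the subalgebra generated by those of positive mark. The bracket of two low monomials is low or lies in $\mathfrak p$. The Jacobi identity, with induction on the length in $\mathfrak p$, shows that $\Lambda+\mathfrak p$ is stable under brackets with low monomials. So it is the whole algebra. Consequently, a monomial of mark at most $D$ is a combination of low monomials in the same letters.

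Take a low monomial with at least $2^\ell$ occurrences of $c$-letters, and follow at each bracket the side that has more of them. This writes it as $\pm\ad\lambda_1\cdots\ad\lambda_s(\lambda_0)$, where $\lambda_0$ is a $c$-letter and at least $\ell$ other $\lambda_i$ contain one. All the partial results have mark at most $D$. By the first step, the monomial vanishes in $\fg$.

\emph{Third step: lowering the threshold.} Mark the $c$-letters by $-c+\epsilon$, with $\epsilon$ a positive infinitesimal. The hypothesis of Lemma \ref{mon} still holds, by Lemma \ref{slack}. A Lie monomial of old mark $-a\leq0$ with at least $2^\ell$ occurrences of $c$-letters has degree greater than $-a$. Its value on $\fm/\fm^2$ is thus in the span of the $X_j$ with $w_j<a$. Only finitely many marks therefore matter for the new filtration $V_a$, and its jumps are attained.

By Remark \ref{marks}, some monomial valuation with weights in $\QQ+\QQ\epsilon$ satisfies $\Sigma_{c-\epsilon}$. This amounts to finitely many linear inequalities, which remain true for small real $\epsilon>0$. This contradicts the minimality of $c$.
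\end{proof}

\section{Local uniformization}
\subsection{Admissible blow-ups}
Suppose that $\Sigma$ has a non-empty frame and threshold $0$. Then $v$ is the monomial valuation in $y_1,\dots,y_r$. Let $e$ be a common denominator of the marks and let $s$ be a new variable. Put $\tau=s^e$ and $y_i'=y_i/\tau^{w_i}$, and extend the derivations by $\zeta s=0$. The \emph{transforms} $f/\tau^a$ and $\zeta/\tau^a$ are regular on $R[s,y']$. Frames transform into frames, and derived elements into derived elements.

Spread this ring out to an invariant open set of $P$, remove $y'=0$ and divide by $\mathbb T\times\Gm$. We get a weighted blow-up \cite{ATW} of an open part of the orbifold, in the presentation of \cite{Wlo}. We call it \emph{admissible} for $\Sigma$ and for any system derived from $\Sigma$.

Let $\nu$ be a valuation of the function field of the orbifold, with values in a divisible group. We extend it to $P$ as follows. Homogeneous units near the center have value zero, and a sum of homogeneous elements of distinct degrees has the least of their values. The center is then an invariant point. The rings $R,R',\dots$ are always the local rings at the successive centers.

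If $(\xi,1)\in\Sigma$, with transform $\xi'$, then
\begin{equation}\label{bound}
\fn(\xi)R'\subset\tau\,\fn(\xi').
\end{equation}
Indeed, in coordinates that include the $y_i$, the Jacobian matrix of $\xi'$ is obtained from that of $\xi$ by a diagonal conjugation, a division by $\tau$ and the addition of a zero row and column.

\begin{proposition}\label{game}
Assume that $(\xi,1)\in\Sigma$, with $\xi\neq0$, and that $\beta=\nu(\fn(\xi))$ lies in the smallest non-zero convex subgroup of the value group. After finitely many admissible blow-ups, the transform of $\Sigma$ is not active.
\end{proposition}
\begin{proof}
By (\ref{bound}), the hypothesis persists. Moreover $\nu(\tau)\leq\beta$, where $\tau$ now denotes the product of the exceptional factors of any sequence of admissible blow-ups.

We use descending induction on the length $r$ of a frame in $\Sigma$, which may be empty. If $r$ exceeds the dimension of the orbifold, $\Sigma$ is not active. Otherwise, assume that $\Sigma$ is active, with threshold $c$. If $c=0$, then $r>0$ since $\xi\neq0$. One blow-up makes some $y_i'$ a unit, and we are done.

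Let $c>0$. By Lemma \ref{acc}, it is enough to reach a transform $\Sigma'$ such that $(\Sigma')_c$ is not active. Note that the transforms of the $c$-letters lie in $\cD'_y$. So, if the frame can be prolonged in $\Sigma_c$, we add the longer frame and conclude by induction. If not, take $\fz$ as in Lemma \ref{loop}, with $N$ so large that
\begin{equation}\label{large}
\lfloor (N-u)/u\rfloor\,\nu(\fm)>u\beta.
\end{equation}

Suppose that we have reached a ring $R'$ where $(\Sigma')_c$ is active, with valuation $v'$. Suppose also that we have a monomial $\rho$ in the exceptional variables, dividing $\tau^u$, such that $\fz'=\fz R'/\rho$ is an ideal and $\sigma=v'(\fz')\leq u$. At the start $\rho=1$. Add to $(\Sigma')_c$ generators of $\fz'$ with mark $\sigma$. The resulting system $\Sigma^*$ has the same valuation $v'$, by (\ref{word}). We claim that the frame can be prolonged in $\Sigma^*$.

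Assume not. Choose $z\in\fz$ with $v'(z/\rho)=\sigma$, and write $z=\sum\theta_iz_i+h$ with $\theta_i\in\cI^0$, $z_i\in\fz$ and $h\in H^N$. Lemma \ref{slack} for $\Sigma^*$ gives $v'(\theta_iz_i/\rho)>\sigma$. Hence $v'(h/\rho)=\sigma$, and some word of mark $-\sigma$ sends $h/\rho$ to a unit. By the same lemma, this word has no $c$-letter. So it is $\tau^\sigma Q$, for a word $Q$ in the letters of $\Sigma$, and $\rho$ is a multiple of $Qh$. Since $v(Qh)\geq N-u$, we have $Qh\in\fm^{\lfloor(N-u)/u\rfloor}$. As $\nu(\rho)\leq u\beta$, this contradicts (\ref{large}).

By induction, we can now make the transform of $\Sigma^*$ inactive. We multiply $\rho$ by the $\sigma$-th power of the new exceptional factor. If the new system $(\Sigma'')_c$ is active, then $v''(\fz'')<\sigma$, for otherwise $v''$ would satisfy the transform of $\Sigma^*$. The numbers $\sigma$ are non-negative and lie in the cyclic group generated by the marks of $\Sigma_c$. So the process stops.
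\end{proof}

\subsection{Reduced models}
Let $\xi$ be a field on an orbifold $\cX$, with nilpotent locus $Z$. A \emph{model} is an orbifold obtained from $\cX$ by successive stack-theoretic Proj's of $\xi$-invariant Rees algebras that are trivial away from the inverse image of $Z$. The field $\xi$ lifts to it. We say that $\xi$ is \emph{reduced} at a point if
$$\xi=\tau\xi_1,\qquad \xi_1\tau\in(\tau),$$
where $\tau$ is a regular function on a chart and $\xi_1$ is regular and non-nilpotent at the point.

\begin{proposition}\label{lu}
For each valuation $\nu$ with a center on $\cX$, there is a model on which $\xi$ is reduced at the center of $\nu$.
\end{proposition}
\begin{proof}
The rank of $\nu$ is finite, and we use induction on it. The trivial valuation is clear. Let $\nu_1$ be the coarsening of $\nu$ by the smallest non-zero convex subgroup. Take a model with $\xi=\tau\xi_1$ reduced at the center of $\nu_1$, and extend the divisor of $\tau$ by closure. Then $\xi_1$ is regular and tangent to this divisor everywhere, as one checks in codimension one.

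Near the center of $\nu$, write a chart as $[\Spec A[t^{\pm1}]^G/\mathbb T]$, and lift $\xi_1$ to a homogeneous derivation that kills the monomials in $t$. Since $\nu_1(\fn(\xi_1))=0$, Proposition \ref{game} applies to the system $\{(\xi_1,1)\}$. By Lemma \ref{nil}, the last transform $\xi'$ is not nilpotent.

On a slice we have $\xi'=\xi_2+\sum g_i\mathsf E_i$, where the $\mathsf E_i$ are the Euler fields and $\xi_2$ is the field induced on the orbifold. Now $\xi'$ kills the monomials in $t$ and the exceptional variables, whose degrees span the rational character space. So $\xi_2$ is tangent to the exceptional divisors, and the $g_i$ are combinations of logarithmic derivatives $\xi_2h/h$. If $\xi_2$ were nilpotent, the valuation of Lemma \ref{nil} would then make $\xi'$ nilpotent. Also $\xi_2\tau/\tau$ is regular, because a valuation that satisfies $(\xi_1,1)$ satisfies $(\xi_1\tau/\tau,1)$. Thus $\xi$ is reduced.

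It remains to extend each local blow-up to a model. Its Rees algebra is $\xi$-invariant and is supported over $Z$, by Lemma \ref{nil}. Extend its generating ideals by schematic closure, take the Proj of the algebra they generate, and resolve. This changes nothing over the given open set.
\end{proof}

\section{Patching}
We keep $\cX$, $\xi$ and $Z$ as above.

\begin{remark}\label{ideal}
Let $\pi:\cY\to\cX$ be a normal modification to which $\xi$ lifts, obtained by blow-ups, Proj's and normalizations supported over $Z$. There is an effective divisor $E$ over $Z$ such that $-E$ is relatively ample on the coarse space. The field $\xi$ is tangent to $E$, because $\fn(\xi)$ is invariant. If $E$ is divisible enough, $\pi_*\cO(-E)$ is an invariant ideal with zeros in $Z$, and its blow-up is the coarse space of $\cY$ relative to $\cX$.
\end{remark}

On a normal modification of $\cX$, we define the \emph{canonical algebra} $\cR=\bigoplus_{j\geq0}\cR_jt^j$ chart by chart:
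$$\cR_j=\{f;\ \omega(f)\geq j\text{ for all divisorial $\omega$ centered on the chart with }\deg_\omega\xi\geq1\}.$$
By Lemma \ref{nil}, it is trivial away from the inverse image of $Z$. The use of iterated derivatives of an ideal in the next proof is close to \cite{ABTW}.

\begin{proposition}\label{patch}
There is a non-zero invariant ideal $\fb_0$, with zeros in $Z$, with the following property. Let $\fb=\fb_0\fb'$, where $\fb'$ is any other such ideal. Then the canonical algebra of the normalized blow-up of $\fb$ is finitely generated. It commutes with regular base changes compatible with $\xi$ and $\Omega$.

Let $\cZ$ be its stack-theoretic Proj and $\Delta$ the exceptional divisor. Then $\xi$ induces a section $\xi_1$ of $T\otimes L(-\Delta)$, tangent to $\Delta$, with $\deg_\omega\xi_1\leq0$ for all divisorial $\omega$ centered on $\cZ$.
\end{proposition}
\begin{proof}
The Zariski--Riemann space is quasi-compact. So Proposition \ref{lu} gives finitely many models such that each valuation has a reduced center on one of them. Let $\fb_0$ be the product of the ideals of Remark \ref{ideal}.

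We may work over a chart of $\cX$. The normalized blow-up of $\fb$ is covered by spectra of rings $(A')^G$ of the following form. The chart $[\Spec A/G]$ belongs to one of our models and $\xi=\tau\zeta$ is reduced on it. The ring $A'$ is the normalization of $A[\fb/b_0]$, with $b_0\in\fb$. The canonical algebra of $(A')^G$ is the invariant part of that of $A'$, so we study the latter.

For $b$ in a finite set of generators of $\fb$, put $b^{(l)}=\tau^l\zeta^lb$. We have
$$b^{(l+1)}=\xi b^{(l)}-l\,\zeta(\tau)\,b^{(l)},\qquad \zeta(\tau)\in(\tau).$$
Hence $b^{(l)}\in\fb A$, and the algebra
$$\cR'=A[\tau t,\ b^{(l)}t^l/b_0\ (l\geq0)]\subset A'[t]$$
is stable under $t\xi$. It is finitely generated, because the ideals $(\zeta^jb;\ j\leq l)$ of $A$ are stationary.

If $\deg_\omega\xi\geq1$, then $\omega(\tau)\geq1$, since $\deg_\omega\zeta\leq0$. It follows that $\omega(b^{(l)}/b_0)\geq l$. So $\cR'\subset\cR$. Conversely, $t\xi$ preserves the normalization of $\cR'[t^{-1}]$ and the minimal primes of $t^{-1}$ in it. These primes give the Rees valuations $\omega$ of $\cR'$. With the normalization $\omega(t^{-1})=1$, they therefore satisfy $\deg_\omega\xi\geq1$. Thus $\cR$ is the integral closure of $\cR'$ in $A'[t]$. This description proves finite generation, and compatibility with localization and regular base change.

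The equation of $\Delta$ is $s=t^{-1}$, and $\xi_1=t\xi$ is regular and tangent to $\Delta$. For $\omega$ centered on $\cZ$, the definition of $\cR$ gives
$$\omega(s)=\min_{j\geq1}\omega(\cR_j)/j\geq\deg_\omega\xi,$$
that is, $\deg_\omega\xi_1\leq0$.
\end{proof}

To prove Theorem \ref{orb}, apply Proposition \ref{patch} to the field that generates $\cL$ on $M_0$. Then take the cyclic model of $(\cZ,L(-\Delta))$. By Lemma \ref{nil}, it has no nilpotent points.

\part{Elimination of the stabilizers}
In this part points are closed, and $\xi$ is a section of $T\otimes L$ with $L$ faithful.

\section{Center manifolds}
\subsection{Prepared points}
Let $p$ have stabilizer $\mu_m$, with $m\geq2$. We work on an \'etale chart with group $\mu_m$. A function has \emph{weight} $j\in\{0,\dots,m-1\}$ if it represents a section of $L^{-j}$. Thus $\xi$ lowers weights by one modulo $m$.

Let $C$ be the fixed locus. Let $\fh\subset\cO_{C,p}$ be the ideal generated by the restrictions of the $\xi f$, with $f$ of weight one. It is enough to take coordinates for $f$. The field is non-singular at $p$ if and only if $\fh=(1)$.

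\begin{definition}
The point $p$ is \emph{prepared} if one of the following holds.
\begin{enumerate}
\item[(a)] $\fh=(1)$.
\item[(b)] $\fh$ is proper and contains two elements with independent differentials.
\item[(c)] There are $e_0,\dots,e_{m-1}$, of weights $0,\dots,m-1$, forming part of a regular system of parameters, with $\xi e_j=e_{j-1}$ for $j\geq1$ and $\fh=(e_0)$. If $m=2$, we also require $e_1=\xi f/f$ for some invariant function $f\neq0$.
\end{enumerate}
\end{definition}

At a singular point, the linear part permutes cyclically the weight spaces of its invertible summand. So the rank is a multiple of $m$. If it is at least $2m$, then (b) holds. We call $p$ \emph{critical of order $m$} if the rank is $m$.

Whenever the rank is positive, a function $e_{m-1}$ with non-zero differential in the invertible summand gives a chain as in (c). For $m=2$ we may take $e_1=\xi f/f$, where $f-1$ is invariant with non-zero differential in that summand. So a critical point is prepared unless $\fh$ is non-principal and fails (b).

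\subsection{A dichotomy}
The next result will be applied to the field on a center manifold, which is nilpotent at the critical points.

\begin{proposition}\label{dich}
Let $\xi$ be a field on an orbifold $\cW$, with $L$ faithful and with nilpotent locus $Z$. There is an invariant ideal $\fc$, with zeros in $Z$, whose blow-up $\cW'$ is regular and has the following property. At each point with non-trivial stabilizer, either $\fh=0$ or $\fh$ contains an element of order at most one.

Once $\fb$ is chosen as in Proposition \ref{patch}, the construction commutes with the base changes considered there.
\end{proposition}
\begin{proof}
Take $\cZ$, $\Delta$ and $\xi_1$ from Proposition \ref{patch}, and put $L_1=L(-\Delta)$. Let $\cW_1$ be the cyclic model of $(\cZ,L_1)$, where we resolve the cone together with a Cartier multiple of $\Delta$. Then $\xi_1$ is nowhere nilpotent on $\cW_1$, and it is tangent to the normal crossings $\QQ$-divisor $\Delta$. Let $\mathfrak j$ be the ideal of $\cW_1$ generated by the local sections of $L_1^{-1}$ defined on open sets of the coarse space.

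Pass to a normalized root stack on which $\Delta$ has an equation $\tau$. There $L=L_1(\Delta)$ and $\xi=\tau\xi_1$. Blow up $\mathfrak j+(\tau)$, normalize, and let $\cW'$ be the cyclic model for $L$. The cone of $\cW'$ maps to that of $\cW$. Since $L$ is faithful on both, we get a representable morphism $\cW'\to\cW$, which is an isomorphism away from $Z$. The field $\xi$ lifts at each step, so Remark \ref{ideal} provides $\fc$.

Consider a point of $\cW'$ with non-trivial stabilizer. There are two cases.

\emph{A section $f$ of $L_1^{-1}$ generates $\mathfrak j+(\tau)$ at the point.} The vector field $\theta=f\xi_1$ is an untwisted section of $T$ on $\cW_1$. It preserves $\mathfrak j$ and $\Delta$, so it lifts to $\cW'$. We have $\xi=(\tau/f)\theta$, and the section $\tau/f$ of $L$ vanishes on the fixed locus. Hence $\fh=0$.

\emph{No such section does.} Then $\tau$ is a generator, and the image $p$ in $\cW_1$ has non-trivial stabilizer. For a section $f$ of $L_1^{-1}$, the quotient $f/\tau$ is a section of $L^{-1}$. Thus $\fh$ contains the restriction of
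$$h=\xi(f/\tau)=\xi_1f-f\,\xi_1\tau/\tau.$$
If $\xi_1$ is non-singular at $p$, we can choose $f$ so that $h$ is a unit. Otherwise, choose $f$ so that $\xi_1f$ has non-zero differential in the invertible summand of the linear part.

For each branch $x_i=0$ of $\Delta$, the function $\xi_1x_i/x_i$ has non-zero weight and so vanishes at $p$. Hence the $dx_i$ lie in the kernel of the linear part, and $dh=d(\xi_1f)$ is independent of them. There is then an invariant vector field $\partial$ near $p$, tangent to $\Delta$, such that $\partial h$ is a unit. It preserves $\mathfrak j$, so it lifts to $\cW'$. There it is tangent to the fixed locus, on which $h$ therefore has order at most one.
\end{proof}

\subsection{Preparation of the critical points}
\begin{proposition}\label{prep}
Let $\cX$ and $\xi$ be as in Theorem \ref{orb}. After blowing up invariant ideals supported over the singular points of $\xi$, we obtain an orbifold on which all the points with non-trivial stabilizer are prepared. The bundle $L$ remains faithful and $\xi$ remains nowhere nilpotent.
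\end{proposition}
\begin{proof}
Blow-ups of invariant ideals are representable and do not change $\deg_\omega\xi$. This gives the last assertion. We treat the critical points of order $m$ for $m=n,n-1,\dots,2$ in turn. Step $m$ will only modify singular points of rank at most $m$, whose stabilizers have order at most $m$. So it does not affect the earlier steps.

Remove the closed set of singular points of rank less than $m$. The set $Z_m$ of those of rank $m$ is closed in what remains. Let $\fn$ be its ideal.

\emph{The center manifold.} For $p\in Z_m$, take the formal Jordan decomposition of $\xi$. Let $I_p\subset\hat\cO_p$ be generated by the eigenfunctions of the semisimple part with non-zero eigenvalue. It defines a regular invariant formal subvariety of codimension $m$, and $\xi I_p$ generates $I_p$. On this subvariety the nilpotent locus of $\xi$ is defined by $\fn$. So $\xi$ acts on each $\fn^j/\fn^{j+1}$, taken modulo $I_p$, as a linear map that is nilpotent on every fiber, and hence nilpotent.

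Put $\mathfrak v_0=\cO$ and let $\mathfrak v_{l+1}$ be generated by $\xi\mathfrak v_l$. By the above, $\mathfrak v_l+\fn^N$ has completion $I_p+\fn^N\hat\cO_p$ at $p$ for large $l$. By noetherianity, this sequence of ideals is stationary. On a chart $[\Spec A/G]$, the stable values define an ideal $I$ of the $\fn$-adic completion $\hat A$, with $I\hat\cO_p=I_p$. The stack
$$\cW=[\Spec(\hat A/I)/G]$$
is regular, and the restriction of $\xi$ to it has nilpotent locus $Z_m$.

On the components of $\cW$ where this restriction is zero we do nothing. The other components have trivial generic stabilizer, because $L$ is faithful. They are orbifolds over $B=(\hat A/I)^G$.

Cover $Z_m$ by finitely many charts. Each ideal $\fb_0$ of Proposition \ref{patch} contains a power of $\fn$, so it comes from an invariant ideal on its chart. Extend these ideals by closure and let $\fb$ be their product. Apply Proposition \ref{dich}, with this $\fb$, to the disjoint union of the $\cW$. The resulting ideals $\fc$ agree on the overlaps and contain a power of $\fn$. Their inverse images in the rings $\hat A$ thus define an invariant algebraic ideal $\tilde\fc$. Extend it to $\cX$ by closure, blow it up and resolve.

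\emph{The new critical points.} Let $q$ be critical of order $m$ on the result. Its image $p$ lies in $Z_m$. Indeed, it is singular with stabilizer of order at least $m$, and nothing was changed at points of greater rank.

Let $b$ be a semi-invariant generator of $\tilde\fc$ at $q$. The function $\xi b/b$ has non-zero weight, so it vanishes at $q$. For $y\in I_p$ we have
$$\xi y/b=\xi(y/b)+(y/b)\,\xi b/b\in\fm_q.$$
Since $\xi I_p$ generates $I_p$, we get $I_p/b\subset\fm_q$. So $q$ lies over the strict transform $\cW'$ of $\cW$.

Write $\hat\cO_p=\hat\cO_{\cW,p}[[y_1,\dots,y_m]]$. At the point in question the blow-up has completed local ring $\hat\cO_{\cW'}[[y/b]]$. This ring is regular, so the resolution does not change it. The $y_i/b$ carry $m$ non-zero eigenvalues. Hence $\cW'$ is the center manifold at $q$.

Take a formal chain $e_0,\dots,e_{m-1}$ generating the ideal of $\cW'$. Then $e_0\in\fh$, and $\fh/(e_0)$ is the corresponding ideal for $\cW'$. If the latter is zero, $\fh$ is principal and (c) holds. Otherwise it contains an element of order one, and (b) holds.
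\end{proof}

\section{Lowering the order of the stabilizers}
We call $(\cX,\xi)$ \emph{good} if $\xi$ has multiplicity at most one at the points with trivial stabilizer and all the other points are prepared. The orbifold of Proposition \ref{prep} is good.

\subsection{The weighted blow-up}
Let $m\geq2$ be the largest order of a stabilizer. The locus $C$ where it is attained is closed and non-singular. Near a point of $C$, take coordinates $z_i$ of weights $a_i\in\{0,\dots,m-1\}$. A function of weight $a$ is a sum of monomials whose total weight is congruent to $a$, hence at least $a$. So the filtration with weights $a_i$ does not depend on the coordinates, and it defines a global weighted blow-up. These weights are in the spirit of the classical toric resolutions of cyclic quotient singularities. Let $\cX'$ be the cyclic model of this blow-up for the twist of $L$ by the exceptional divisor.

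Locally, put $z_i=s^{a_i}z_i'$ and $x=s^m$. The cone $P'$ is already non-singular. It has \'etale coordinates $x$ and $z_i'$, of degrees $-m$ and $a_i$, and the $z_i'$ of positive degree do not all vanish. We have $\cX'=[P'/\Gm]$. On $E=\{x=0\}$ the stabilizers have order at most $m-1$.

For $f$ of weight $a$, put $f'=f/s^a$. The field $\xi'=s\xi$ is homogeneous of degree $-1$ and kills $x$. It satisfies
$$\xi'f'=(\xi f)'\quad\text{if }a\geq1,\qquad \xi'f=x\,(\xi f)'\quad\text{if }a=0.$$
On $E$, a function of weight zero is the pull-back of its restriction to $C$.

Take $q\in E$ over $p\in C$, with stabilizer $\mu_j$. Choose a homogeneous unit $u$ of degree $j$ at $q$. On the slice $u=1$, the field of $\cX'$ is $\eta=\xi'-g\mathsf E$, where $\mathsf E$ is the Euler field and $g=\xi'u/(ju)$. For $h$ homogeneous of degree $d$ we get
\begin{equation}\label{slice}
\eta h=\xi'h-d\,g\,h,\qquad\text{and in particular}\quad \eta x=m\,g\,x.
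\end{equation}
If $j\geq2$, then $g$ has non-zero weight, so it vanishes on the fixed locus $C'$ of $\mu_j$.

\begin{proposition}\label{econ}
Assume that $\cX$ is good. If $m\geq3$, then $\cX'$ is good. If $m=2$, then $\cX'$ is a non-singular projective variety. In that case, a point of multiplicity at least two lies over a point of type {\rm(c)} and has $e_1'\neq0$.
\end{proposition}
\begin{proof}
Only the points $q\in E$ need to be examined. We start with two observations.

First, suppose that $\xi'(q)\neq0$. Then either $\eta$ is non-singular, or $g(q)\neq0$. In the second case $j=1$, and $\eta x$ has order one. So $q$ satisfies the required condition. This covers the case where $p$ is of type (a).

Second, suppose that $j=1$ and that some $f$ of weight one has $f'(q)=0$, with $\xi f|_C$ of order one at $p$. Then $\eta$ has multiplicity at most one at $q$. Indeed, if $g(q)=0$, the function $\eta f'=\xi f-gf'$ has order one, and otherwise $\eta x$ does.

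Let $p$ be of type (b), with functions $f_1,f_2$ of weight one giving the two elements of $\fh$. If $j=1$, some non-trivial combination of $f_1'$ and $f_2'$ vanishes at $q$, and the second observation applies. If $j\geq2$, then $\eta f_i'=\xi f_i$ on $C'$. These functions have independent differentials, since $C'\cap E\to C$ is smooth. So $q$ is of type (b).

Let $p$ be of type (c), and include the $e_i$ among the coordinates. If $m=2$, then $j=1$, and the second observation settles the points with $e_1'(q)=0$.

Assume now that $m\geq3$. We have $\xi'e'_{i+1}=e_i'$. By the first observation, we may suppose that $e_1',\dots,e'_{m-2}$ vanish at $q$. There are three cases.

\emph{Case $j=1$.} The second observation applies to $f=e_1$.

\emph{Case $2\leq j\leq m-2$.} The functions $e_1'$ and $e'_{j+1}$ have weight one for $\mu_j$. By (\ref{slice}), the new ideal $\fh'$ contains $e_0$ and $e_j'$. These are two invariant coordinates at $q$, so (b) holds.

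\emph{Case $j=m-1$.} Here $x$ has non-zero weight, so $C'\subset E$. The coordinates of weight one are the $z_i'$ with $a_i=1$, together with $x$ if $j=2$. By (\ref{slice}), $\fh'$ is the pull-back $(e_0)$ of $\fh$. In particular $\eta$ is singular at $q$. Moreover
$$\eta e_i'\equiv e'_{i-1}\pmod{\fm_q^2},\qquad 1\leq i\leq m-2.$$
So the successive derivatives of $e'_{m-2}$ form a chain as in (c).

If $j=2$, we must also start the chain with a logarithmic derivative. When $e_2'(q)=0$, take $f=1+e_2'$, for which $\eta f/f\equiv e_1'$ modulo $\fm_q^2$. When $e_2'(q)\neq0$, take $u=e_2'$ and $f=x^2$. Then $g=e_1'/2$ and $\eta f/f=3e_1'$. In both cases (c) holds.
\end{proof}

\section{The last blow-up}
We now prove Theorem \ref{main}. After a resolution, we may assume that $M_0$ is non-singular. Apply Theorem \ref{orb} and Proposition \ref{prep}, and then Proposition \ref{econ} as long as there are non-trivial stabilizers. We obtain a non-singular projective variety $M_1$ with a field $\eta$ that spans $\cL$. Points of multiplicity at least two can only come from a final step with $m=2$. We keep the notations of that step.

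The points of type (c) form the part of the zero set of $\fh$ that has codimension one in $C$. This is a closed non-singular hypersurface of $C$. Let $Y\subset M_1$ be its inverse image in $E$. It is closed and non-singular, with local ideal $I_Y=(e_0,x)$, and it contains all the points of multiplicity at least two. The formulas for $\xi'$ show that $\eta$ vanishes on $Y$. So we can write locally
$$\eta=e_0\theta_0+x\theta_1,$$
with $\theta_0,\theta_1$ regular. At a point of multiplicity at least two we can use the slice $e_1'=1$. There $g=e_0$, and the function $f$ of condition (c) gives
\begin{equation}\label{logs}
\eta x/x=2e_0,\qquad \eta f/f=s\,e_1=x.
\end{equation}

Let $J$ be the smallest ideal that contains $I_Y$ and is stable under $[\partial,\eta]$ for all the local vector fields $\partial$. Since
$$[\partial,\eta]\equiv\partial(e_0)\,\theta_0+\partial(x)\,\theta_1\pmod{I_YT},$$
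it is locally the smallest ideal containing $I_Y$ that is stable under $\theta_0$ and $\theta_1$. In particular it is coherent and does not depend on the trivialization of $L$.

Let $M$ be the resolution of the blow-up of $J$, and let $\tau\in J$ be a local generator of $J\cO_M$. The fields $\theta_0$ and $\theta_1$ preserve $J$, and so does $\tau\partial$ for every $\partial$ on $M_1$. Hence they all lift to $M$. It follows that
$$\eta'=\eta/\tau=(e_0/\tau)\,\theta_0+(x/\tau)\,\theta_1$$
is regular.

Suppose that $\eta'$ has multiplicity at least two at $q\in M$. Let $p$ be the image of $q$ in $M_1$, let $\omega=\operatorname{ord}_q$, and put $a=1+\omega(\tau)$. We have $\deg_\omega\eta'\geq1$ and $\deg_\omega(\tau\partial)\geq-1$. Therefore
$$\deg_\omega\eta\geq a,\qquad \deg_\omega\partial\geq-a$$
for every vector field $\partial$ at $p$.

For $h\in\fm_p$, these inequalities show that $\eta h$ and all the $\partial\eta h$ have positive value. So $\eta$ has multiplicity at least two at $p$, and (\ref{logs}) gives $\omega(I_Y)\geq a$. The brackets $[\partial,\eta]$ have degree at least zero, so $\omega(J)\geq a$ as well. This contradicts $\omega(J)=\omega(\tau)=a-1$.

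Thus $\eta'$ has multiplicity at most one everywhere on $M$. It is a multiple of the local generator of $\cL$, so the same is true of $\cL$.

Finally, all the modifications lie over singular points of $\cL$ in $M_0$. Over the elementary points, only those of Proposition \ref{prep} take place, and they create no nilpotent points. This completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{ABTW} D. Abramovich, A. Belotto da Silva, M. Temkin, J. W{\l}odarczyk: \emph{Principalization on logarithmically foliated orbifolds}. arXiv:2503.00926.
\bibitem{ATW} D. Abramovich, M. Temkin, J. W{\l}odarczyk: \emph{Functorial embedded resolution via weighted blowings up}. Algebra Number Theory 18 (2024).
\bibitem{Bel} A. Bella\"{\i}che: \emph{The tangent space in sub-Riemannian geometry}. Progr. Math. 144, Birkh\"auser (1996).
\bibitem{BR} D. Bergh, D. Rydh: \emph{Functorial destackification and weak factorization of orbifolds}. arXiv:1905.00872.
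\bibitem{CCS} C. Camacho, F. Cano, P. Sad: \emph{Absolutely isolated singularities of holomorphic vector fields}. Invent. Math. 98 (1989).
\bibitem{Can} F. Cano: \emph{Desingularization strategies for three-dimensional vector fields}. Lecture Notes in Math. 1259, Springer (1987).
\bibitem{CRS} F. Cano, C. Roche, M. Spivakovsky: \emph{Reduction of singularities of three-dimensional line foliations}. arXiv:1009.1348.
\bibitem{CS} P. Cascini, C. Spicer: \emph{Recent progress on the Minimal Model Program for foliations}. arXiv:2604.09027.
\bibitem{Ent} \emph{Entire curves on surfaces of general type}. Preprint, arXiv:2612.24584.
\bibitem{LM} Y. Loizides, E. Meinrenken: \emph{Singular Lie filtrations and weightings}. arXiv:2201.00442.
\bibitem{Mac} D. Maclagan: \emph{Antichains of monomial ideals are finite}. Proc. Amer. Math. Soc. 129 (2001).
\bibitem{MP} M. McQuillan, D. Panazzolo: \emph{Almost \'etale resolution of foliations}. J. Differential Geom. 95 (2013).
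\bibitem{Pan} D. Panazzolo: \emph{Resolution of singularities of real-analytic vector fields in dimension three}. Acta Math. 197 (2006).
\bibitem{RR} J. C. Rebelo, H. Reis: \emph{On resolution of 1-dimensional foliations on 3-manifolds}. arXiv:1712.10286.
\bibitem{Ree} D. Rees: \emph{Izumi's theorem}. In Commutative Algebra, MSRI Publ. 15, Springer (1989).
\bibitem{Sei} A. Seidenberg: \emph{Reduction of singularities of the differential equation $A\,dy=B\,dx$}. Amer. J. Math. 90 (1968).
\bibitem{Sei2} A. Seidenberg: \emph{Derivations and integral closure}. Pacific J. Math. 16 (1966); \emph{Differential ideals in rings of finitely generated type}. Amer. J. Math. 89 (1967).
\bibitem{Tem} M. Temkin: \emph{Functorial desingularization over $\mathbf Q$: boundaries and the embedded case}. arXiv:0912.2570.
\bibitem{Wlo} J. W{\l}odarczyk: \emph{Functorial resolution by torus actions}. arXiv:2203.03090.
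\end{thebibliography}
\end{document}
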